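\documentclass[12pt,leqno]{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}

\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\ep}{\varepsilon}

\begin{document}

\title{Planar curves without inverse tangencies}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
No algorithm decides whether two planar curves with two components are regularly homotopic without inverse tangencies. Curves with one component are classified by order 1 invariants once a fixed number of curls is added.
\end{abstract}

\maketitle

\section{Introduction}\label{intro}

A generic regular homotopy of planar curves passes three kinds of singularities: triple points, direct tangencies and inverse tangencies. Forbidding one of them gives a classification problem, and Arnold's $St$, $J^+$, $J^-$ \cite{a} are the first invariants of these three problems. Nowik found all order 1 invariants in \cite{n1}. He showed in \cite{n2} that, when nothing is forbidden, quadratically many singularities suffice to connect two regularly homotopic curves, and are sometimes needed. For curves without triple points, finite order invariants are complete \cite{me}. Curves without direct tangencies are studied through Legendrian knots \cite{g},\cite{ng}. For curves without inverse tangencies, order 1 refinements of $J^-$ appear in \cite{ai},\cite{tc}. Other restricted sets of moves are considered in \cite{hy},\cite{it}.

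We prove that the last of Arnold's three problems is algorithmically unsolvable for curves with two components. So it has no computable complete system of invariants, and no recursive function can replace the quadratic bound. For one component we show that every finite order invariant of this problem is determined by the Whitney number and a single order 1 invariant. These two also classify all curves which carry $N$ pairs of opposite curls, where $N$ is an absolute constant. We do not settle decidability for the remaining one-component curves, nor for the $J^+$ problem.

The unsolvable instances consist of a rigid component, which encodes a group, and a flexible component, which encodes a word. Several of the tools are classical. Adding small pieces to gain flexibility follows Fuchs and Tabachnikov \cite{ft}. The elimination of kinks is due to Trace \cite{tr}, and the relations among triple point moves are as in \cite{o}. The effect of finger moves on a fundamental group goes back to Casson \cite{ca}, and nilpotence arising from commuting meridians to Milnor \cite{m}. A curve whose structure persists under a restricted set of moves was used in \cite{hy}.

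Section \ref{state} states the results. Section \ref{formal} introduces formal curves, and Section \ref{flex} uses them to classify flexible curves. In Section \ref{rigid} we construct the rigid component, and in Section \ref{prf} we prove unsolvability. The algebraic theorem on which this rests is proved in Section \ref{alg}.

\section{Definitions and statement of results}\label{state}

A \emph{curve} is an immersion of finitely many oriented circles in $\R^2$. Unless it occurs within a homotopy, we assume that its only multiple points are transverse double points, called \emph{crossings}. The two preimages of a crossing are its \emph{passes}. Up to isotopy, a curve is a finite combinatorial object.

\begin{dfn}
Two curves are \emph{equivalent}, $c\sim c'$, if they are joined by a regular homotopy in which no two points ever have the same image and opposite tangent directions. A curve with two components is \emph{splittable} if it is equivalent to one whose components are disjoint.
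\end{dfn}

Thus $\sim$ is generated by isotopy, direct tangency moves and triple point moves.

\begin{thm}\label{main}
There is a one-component curve $Y$ such that no algorithm decides, given a one-component curve $x$, whether $Y\cup x$ is splittable. Nor does any algorithm decide whether two given two-component curves are equivalent.
\end{thm}

\begin{cor}
For equivalent two-component curves with at most $n$ crossings, no recursive function of $n$ bounds the number of moves, or the number of crossings, needed to pass from one to the other. No recursively enumerable family of computable integer valued invariants separates the equivalence classes.
\end{cor}

\begin{proof}
A bound would reduce equivalence to a finite search. Given a separating family, we could search simultaneously for a sequence of moves and for an invariant which differs.
\end{proof}

A \emph{bead} is a generic immersed arc in a disc, which agrees with an oriented diameter near its ends. Beads are equivalent if they are so within the disc, relative to their ends. They are multiplied by concatenation. Let $\ell_+,\ell_-$ be the beads consisting of one counterclockwise or one clockwise curl. These lie on the left and on the right of the strand respectively. Put
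$$W=\ell_+\ell_-,\qquad W'=\ell_-\ell_+ .$$
We write $cB$ for the curve $c$ with a small copy of the bead $B$ inserted in an edge. We will see that the class of $cW$ does not depend on the edge, within a given component.

An \emph{angle function} on a strand is a continuous lift $\theta$ to $\R$ of its tangent direction. Given angle functions at the passes $p,q$ of a crossing, the \emph{label} $k(p,q)$ is the integer nearest to $(\theta(q)-\theta(p))/2\pi$. The \emph{sign} $\ep(p,q)$ is the sign of $\sin(\theta(q)-\theta(p))$. Both are antisymmetric. A crossing keeps its label as long as it exists, and a direct tangency creates two crossings with equal labels and opposite signs.

Let $x$ be a one-component curve or a bead, with Whitney number $\omega$. Put $[j]=t^j-t^{\omega-j}$ in the first case and $[j]=t^j$ in the second, and define
$$\Lambda(x)=\sum \ep(p,q)\,[k(p,q)]\ \in\ \Z[t,t^{-1}].$$
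The sum is over the crossings, and $\theta$ is continued forward along $x$ from $p$ to $q$. For a bead, $p$ is the earlier pass. For a closed curve the choice of $p$ is immaterial. Clearly $\Lambda$ is an invariant of $\sim$. It is of order 1: in the notation of \cite{n1} it is the image of $F$ under $X^{a_1,b_1}_{a_2,b_2}\mapsto t^{a_1-a_2}-t^{b_1-b_2}$. The crossings of $\ell_+$ and $\ell_-$ contribute $-[1]$ and $[-1]$, so
\begin{equation}\label{addw}
\Lambda(xW)-\Lambda(x)=[-1]-[1]\neq0 .
\end{equation}

\begin{thm}\label{class}
There is an integer $N$ such that, for any one-component curves $x,x'$, we have $xW^N\sim x'W^N$ if and only if $\omega(x)=\omega(x')$ and $\Lambda(x)=\Lambda(x')$.
\end{thm}

Recall that an invariant has \emph{order $n$} if its alternating sum over the resolutions of any curve with $n+1$ tangencies or triple points is zero.

\begin{cor}
A finite order invariant $f$ of one-component curves which is constant on equivalence classes, with values in any abelian group, is a function of $\omega$ and $\Lambda$.
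\end{cor}

\begin{proof}
Let $f$ have order $n$. The $(n+1)$st difference of the sequence $f(xW^j)$, $j\ge0$, is an alternating sum over the choice of a straight arc or $W$ in each of $n+1$ disjoint discs. These two beads are regularly homotopic, so the sum telescopes into sums of the kind which vanish. Hence $f(x)$ is determined by the terms with $j\geq N$, and Theorem \ref{class} applies.
\end{proof}

\section{Formal curves}\label{formal}

In this section $c=Y\cup x$, where $x$ is a one-component curve and $Y$ is a curve, possibly empty. When $Y$ is empty, $x$ may also be a bead. Beads will be inserted only in $x$.

\begin{dfn}
A \emph{formal curve} is such a $Y\cup x$ together with a continuous field $\tau$ of unit vectors along it, whose two values at a crossing are never opposite. We require $\tau$ to be the unit tangent along $Y$ and near the ends of a bead, and we consider it up to homotopy among such fields. The labels and the number $\omega$ of a formal curve are computed from $\tau$ in place of the tangent. The signs are those of the underlying curve.
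\end{dfn}

The number $\omega$ and the labels at crossings involving $x$ may be prescribed arbitrarily. They determine $\tau$, since they impose convex conditions on its lift. We allow the following \emph{formal moves}. Each takes place in a disc, in which a lift of $\tau$ is chosen along each strand, and surviving crossings keep their labels.
\begin{itemize}
\item[(M1)] Add or remove a kink of $x$ with label 0.
\item[(M2)] Add or remove a bigon with two equal labels. If both strands belong to $Y$, this means that the tangency is direct.
\item[(M3)] Pass a triple point of strands $1,2,3$, provided that the \emph{defect} $k(1,2)+k(2,3)+k(3,1)$ lies in $\{-1,0,1\}$.
\end{itemize}

A \emph{realization} of a formal curve is a curve obtained by inserting curls in $x$, so that its true Whitney number, and its true labels at the old crossings, are the formal ones. Inserting curls raises the true angle function at a pass $p$ by $2\pi h(p)$, and any integers $h(p)$ on $x$ can be obtained. On $Y$ we have $h=0$. The requirement prescribes $h(q)-h(p)$ at each crossing, so realizations exist.

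Let $\approx$ be the equivalence relation generated by $\sim$ and by insertion of $W$ or $W'$ in $x$.

\begin{lemma}\label{push}
\begin{enumerate}
\item Suppose two oppositely directed strands bound a bigon, and one side of the bigon carries one curl, lying outside the bigon. This is equivalent to two disjoint strands, with the curl remaining on its strand.
\item All realizations of a formal curve are related by $\approx$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Start from disjoint, oppositely directed strands $a,b$, with a curl on $a$ facing $b$. The far end of the curl is directed like $b$. Push it across $b$, and then push the crossing of the curl across $b$ by a triple point move. This gives the required configuration.

(2) The numbers $h$ and $\omega$ determine the signed number of curls on each edge. So it suffices to change $h$ by 1 at both passes of a self-crossing of $x$. Consider strands $a,b$ with three successive crossings, met by $a$ in the order $u,v,w$ and by $b$ in the order $w,v,u$. One of the two bigons lies on the left of both strands, and the other on the right. Put a curl on $a$ outside the bigon $uv$, and a curl on $b$ outside the bigon $vw$. They have opposite signs, say $\sigma$ and $-\sigma$.

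By (1) we may remove either bigon. Removing $uv$ leaves one crossing, with the curl on $a$ before it and the curl on $b$ after it. Removing $vw$ leaves the same crossing, with the curl on $a$ after it and the curl on $b$ before it. These two configurations differ by $\sigma$ in both values of $h$.
\end{proof}

\begin{prop}\label{transfer}
Suppose two formal curves are related by formal moves, and their underlying components $x$ have the same true Whitney number. Then their realizations are related by $\approx$.
\end{prop}

\begin{proof}
\emph{Move} (M2). Choose a realization with no curls on one side of the bigon. If a side belongs to $Y$, take that side. Equality of the labels then determines the signed number of curls on the other side. For a direct bigon it is zero, and the move is an equivalence. For an inverse bigon we get the configuration of Lemma \ref{push}(1), since that configuration has equal labels.

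\emph{Move} (M3). If all three strands belong to $Y$ there is nothing to prove. Let $d$ be the defect, and $d_0$ the defect computed from the true tangents of the underlying curve. We may assume the triangle has straight sides. Adding the three angles gives $d_0=-\ep$ if $\ep(1,2)=\ep(2,3)=\ep(3,1)=\ep$, and $d_0=0$ otherwise. If $d=d_0$, then $h$ may be taken constant along each of the three strands, and the move is realized by a true triple point move. So, for each $d\in\{-1,0,1\}$, the claim holds for some choice of the three signs.

We now show that one sign may be changed at a time. Suppose the crossing $v$ of strands 1 and 2 is to pass strand 3. On the far side of strand 3, create by (M2) two crossings $v',v''$ of strands 1 and 2, with the label of $v$, and with $v'$ nearer to strand 3. Move $v'$ across strand 3 and cancel it with $v$ by (M2). This expresses the move at $v$ through the move at $v'$, which has the same labels and differs only in $\ep(1,2)$.

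The two moves (M2) are allowed if strand 1 or strand 2 belongs to $x$. If both belong to $Y$, they are allowed when these strands cross strand 3 in the same direction. We arrange this by first changing $\ep(1,3)$ if necessary. So the claim holds for all signs.

\emph{Move} (M1). A kink with label 0 slides through a crossing by moves (M2) and (M3) of defect 0. Two adjacent opposite kinks with label 0 cancel by such moves, all labels being 0. So, instead of deleting a kink we keep it, and instead of creating one we create an opposite pair. We slide the superfluous kinks out of the way of each later move. At the end they cancel, by the assumption on Whitney numbers.
\end{proof}

Call a bead $B$ \emph{mobile} if it can be moved along its strand through any crossing, by an equivalence supported near the crossing. Then the class of $cB$ does not depend on the edge of $x$ chosen. Moreover $c\sim c'$ implies $cB\sim c'B$, since $B$ can be moved out of the way of each move.

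\begin{lemma}\label{mob}
$W$ and $W'$ are mobile.
\end{lemma}

\begin{proof}
After rounding corners, the polygonal path
\begin{gather*}
(-9,0),\ (0,0),\ (0,-6),\ (3,-6),\ (-6,-3),\ (-6,-1),\\
(-3,-1),\ (-3,-8),\ (5,-8),\ (5,0),\ (9,0)
\end{gather*}
is a copy of $W$, with crossings at $(0,-5)$ and $(-3,-4)$. Its directions all differ from $(-1,0)$ by more than $18^\circ$. By an isotopy, make the given strand horizontal, and let the other strand cross it in a direction within $10^\circ$ of $(1,0)$. Translating a small copy of the polygon through the crossing creates no inverse tangency. Reflect to obtain $W'$.
\end{proof}

\begin{lemma}\label{stable}
If $c=Y\cup x\approx c'=Y'\cup x'$ and $\Lambda(x)=\Lambda(x')$, then $cW^n\sim c'W^n$ for some $n$.
\end{lemma}

\begin{proof}
By mobility, $WW=\ell_+W'\ell_-\sim WW'$. So a large stock of copies of $W$ can supply or absorb every pair inserted or deleted between $c$ and $c'$. Thus $cW^n\sim c'W^m$ for some $n,m$, and $n=m$ by \eqref{addw}.
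\end{proof}

\section{Flexible curves}\label{flex}

We first classify formal curves, and then bound the number $n$ of Lemma \ref{stable} independently of the curves.

\begin{prop}\label{clasp}
If two one-component curves, or two beads, $x,x'$ have the same $\omega$ and $\Lambda$, then $x\approx x'$.
\end{prop}

\begin{proof}
Let $\iota(z,u)=(z,-u)$ on $\R^2\times S^1$. For beads, replace $\R^2$ by the disc. A formal curve is a curve $X=(x,\tau)$ in this space which is disjoint from $\iota X$. Call a homotopy of $X$ \emph{admissible} if it preserves this disjointness. Note that $X$ may pass through itself. A generic admissible homotopy projects to a sequence of formal moves. Indeed, at a triple point the three angle differences add up to zero, and each is less than $\pi$ away from $2\pi$ times its label. By Proposition \ref{transfer}, it suffices to join the tangent lifts $X,X'$ of $x,x'$ admissibly.

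Let $r$ denote the true Whitney number of the curve underlying a formal curve. Then $\widetilde\Lambda=\Lambda+(r-\omega)[0]$ is unchanged by formal moves, and agrees with $\Lambda$ on tangent lifts.

Since $\omega(x)=\omega(x')$, there is a generic homotopy from $X$ to $X'$. It passes $X$ through $\iota X$ finitely many times. Each passage changes one label between $j$ and $j+1$ for some $j$, and so changes $\widetilde\Lambda$ by $\pm([j+1]-[j])$. We call $j$ its \emph{type}. For closed curves the type is defined up to $j\leftrightarrow\omega-1-j$, and
$$[j+1]-[j]=(t-1)(t^j+t^{\omega-1-j}).$$
In both cases the polynomials belonging to distinct types are linearly independent.

A \emph{cord} is a generic arc $\gamma$ from a point $X(p)$ to a point $\iota X(q)$, with $p\neq q$. To add a \emph{clasp} along $\gamma$ is to push a thin finger of $X$ along $\gamma$ and through $\iota X$, the image under $\iota$ moving accordingly. Each passage adds a clasp along a short cord. Carrying these cords backward along the homotopy, we see that $X'$ is admissibly homotopic to $X$ with finitely many clasps.

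We claim that the cords may be changed by arbitrary homotopies, with their ends sliding and $p\ne q$. By an isotopy, the clasp can be placed at any point of $\gamma$. The part of $\gamma$ before it is then a finger of $X$, and the part after it is a finger of $\iota X$. On $\iota\gamma$ the roles are reversed. So $\gamma$ can pass admissibly through $X$, through $\iota X$, and through any other cord or its image: we place the clasp so that the two colliding pieces both belong to $X$, or both to $\iota X$. To pass $\gamma$ through itself, place the clasp at an end. To pass a point $\gamma(s)$ through $\iota\gamma(s')$, place it between $s$ and $s'$, which are distinct since $\iota$ has no fixed points. This proves the claim.

The type of a cord is the degree, in the $S^1$ factor, of the loop formed by $X$ from $p$ to $q$, a clockwise half turn, and $\gamma$ reversed. We may replace $\gamma$ by $\iota\gamma$ reversed, which exchanges $p$ and $q$; for beads we take $p<q$. Since $\pi_1(\R^2\times S^1)=\Z$, cords of the same type can be made parallel. A full twist of a finger is undone by passing $X$ through itself. Hence there are just two clasps along a given cord. They have opposite effects on $\widetilde\Lambda$, and they cancel when placed side by side. As $\widetilde\Lambda(X)=\widetilde\Lambda(X')$, the clasps of each type cancel in pairs.
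\end{proof}

\begin{lemma}\label{anti}
There is a bead $D$ with $\omega(D)=0$ and $\Lambda(D)=-\Lambda(W)=t-t^{-1}$.
\end{lemma}

\begin{proof}
Take two round circles which cross at two points. Let $U$ be a bead which runs $m$ times along the first circle in a narrow spiral, and then $m$ times along the second. Join the pieces by arcs of bounded complexity, and add $O(m)$ kinks to make the Whitney number zero. The two spirals cross in two $m\times m$ grids. Taking the earlier pass first, the signs are $+1$ in one grid and $-1$ in the other. There are $O(m)$ other crossings, and the true angle function $\theta$ has total variation $O(m)$.

Make $U$ into a formal bead with $\omega=0$, with label $1$ in the positive grid, $-1$ in the negative grid, and $0$ elsewhere. Within a grid, the strands of each spiral are nearly parallel. So there is a realization in which $h$ is constant along each strand of each grid, and $h=-\theta/2\pi+O(1)$ at all passes. There are $O(m)$ edges outside the grids, so $h$ has total variation $O(m)$. This realization therefore uses $b=O(m)$ curls of each sign, and its invariant is
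$$(m^2-b)(t-t^{-1})+\text{const}.$$
The constant is zero, since the value of $\Lambda$ at $t=1$ is a regular homotopy invariant and $\omega=0$. Take $m$ so large that $m^2>b$, and append $m^2-b-1$ copies of $W$.
\end{proof}

\begin{prop}\label{uniform}
There is an integer $N$ such that Lemma \ref{stable} always holds with $n=N$.
\end{prop}

\begin{proof}
By Proposition \ref{clasp}, $WD$ is related by $\approx$ to the trivial bead. By Lemma \ref{stable} there is $N\geq 1$ with
$$W^ND\sim W^{N-1}.$$
Put $E_n=W^ND^n$. Then $W^N\sim W^nE_n$ for all $n$.

The bead $E_n$ is mobile. To move one copy of $D$ through a crossing, bring $W^N$ next to it, replace $W^ND$ by $W^{N-1}$, move this through the crossing, and restore $W^ND$. Repeat for each copy. Now if $cW^n\sim c'W^n$, then
$$cW^N\sim cW^nE_n\sim c'W^nE_n\sim c'W^N .$$
\end{proof}

Theorem \ref{class} follows from Propositions \ref{clasp} and \ref{uniform}, and from \eqref{addw}. Some curls are really needed: the embedded circle admits no move at all, yet inserting $WD$ changes neither $\omega$ nor $\Lambda$.

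\section{A rigid curve}\label{rigid}

The \emph{index} of a face is the winding number of the curve around it. Call a one-component curve with at least one crossing \emph{rigid} if:
\begin{enumerate}
\item all its faces have index 0, 1 or 2;
\item no face of index 0 or 2 has exactly one or three corners;
\item no face of index 1 has exactly two corners.
\end{enumerate}
A \emph{contact} is an arc in a face of index 1, joining a side which borders index 0 to a side which borders index 2. A direct tangency move can be made along a contact. The \emph{label} of the contact is the label of the crossings so created.

\begin{lemma}\label{rig}
Up to isotopy, any sequence of moves starting from a rigid curve $Y$ consists of direct tangency moves only. Each curve in the sequence agrees with $Y$ outside disjoint thin neighborhoods of crossings and contacts of $Y$. In each such neighborhood it consists of two strands running in the same direction and crossing some number of times, and each move takes place in such a neighborhood.
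\end{lemma}

\begin{proof}
Consider any curve satisfying (1). Around each crossing the indices are $0,1,2,1$. Smooth all crossings according to orientation. The faces of index 0 and 2 persist, and those of index 1 merge into a surface $S$. The crossings are recorded by disjoint arcs in $S$, each joining a face of index 0 to a face of index 2. A direct tangency move preserves (1), preserves $S$ up to isotopy, and adds or removes two parallel arcs.

For $Y$ itself no two arcs are parallel, since an innermost parallel pair would contradict (3). So after any sequence of direct tangency moves, each original arc is present in an odd number of parallel copies, and every other class of arcs in an even number. This is the description claimed.

It follows that a face of index 0 or 2 always has at least as many corners as it had in $Y$, with the same parity. By (2) it is never a triangle. A face of index 1 has an even number of corners, since its sides border index 0 and index 2 alternately. So no triple point move ever becomes possible.
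\end{proof}

Suppose $\omega(Y)=0$, and let $\theta$ be an angle function on all of $Y$. Then $Y$ is the projection of the knot
$$K=\{(Y(s),\theta(s)-\pi)\}\subset\R^2\times\R .$$
We describe a homomorphism $\rho$ from the group of $K$ by its \emph{colors}, that is, the images of the Wirtinger generators of the edges. A \emph{lift} of a one-component curve $x$ with $\omega(x)=0$ is a loop $(x,\theta_x)$, where $\theta_x$ is an angle function. At a crossing of $x$ with a strand $y$ of $Y$, the lift passes over $K$ if $k(y,x)\geq0$, and under $K$ if $k(y,x)\le-1$.

\begin{lemma}\label{obs}
Let $Y$ be rigid with $\omega(Y)=0$, and suppose that the two colors at each contact of label 0 commute. If $\omega(x)=0$ and $Y\cup x$ is splittable, then $\rho$ is trivial on every lift of $x$.
\end{lemma}

\begin{proof}
Continue $K$ and the lift of $x$ along the homotopy. They never meet, since a meeting would be an inverse tangency. The knot $K$ moves by an isotopy, except at direct tangencies of label 0, where it passes through itself.

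Consider the neighborhoods of Lemma \ref{rig}. In one with nonzero label, the moves are second Reidemeister moves of $K$. In one with label 0, the two strands have commuting colors; this includes the crossings of $Y$, since each has a contact cutting off an adjacent corner. There each strand keeps its color, whatever the crossings. So the colors outside the neighborhoods define a homomorphism at every stage, and its value on the lift of $x$ is constant up to conjugacy. When $x$ is disjoint from $Y$, this value is trivial.
\end{proof}

A \emph{marked diagram} $C$ is an oriented knot diagram, with at least one crossing, in which some crossings are declared \emph{flat}. Its group $\Gamma(C)$ is the quotient of the knot group in which the generators at each flat crossing commute. The over and under information at flat crossings is thus immaterial. We now construct from $C$ a curve $Y$, and a homomorphism $\rho$ into $\Gamma(C)$, as in Lemma \ref{obs}.

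\medskip
\emph{Step 1: two beads.} Start with the bead $\ell_+$, and with the bead obtained by inserting two curls $\ell_-$ in the loop of $\ell_+$. Their Whitney numbers are $1$ and $-1$, and all their labels are $\pm1$. If either is inserted in an edge with index 1 on its left, all its faces have index 0, 1 or 2.

By two direct tangency moves, replace each crossing of these beads by five crossings in a row. Their labels are equal and their signs alternate, so every second one satisfies $\pi<|\theta(q)-\theta(p)|<2\pi$. Replace each of those by three crossings in a row, by an inverse tangency move at the angle $\pm\pi$. Call the resulting beads $G_+,G_-$.

Their labels lie in $\{-1,0,1\}$, and their faces still have index 0, 1 or 2. Each former corner of index 0 or 2 has become five corners. The new faces of index 0 or 2 are bigons, and the new faces of index 1 have four corners.

\medskip
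\emph{Step 2: the band.} Add two kinks, with flat crossings, to each edge of $C$. Thicken the result to a narrow immersed band, and orient its boundary with the band on the left. One boundary curve $Y_1$ is directed like $C$, and the other, $Y_2$, oppositely. The square overlaps at the crossings have index 2. The pieces of band between overlaps, which we call \emph{segments}, have index 1. The remaining faces have index 0.

Each edge of $C$ gives five segments. The two which adjoin the original crossings are called \emph{outer}. The two loops and the middle segment are called \emph{inner}.

Choose an edge of $C$ on the unbounded face, and let $g\in\Gamma(C)$ be its generator. Cut the band across the middle segment of this edge. The boundary is now a single curve. It consists of $Y_1$, $Y_2$, and two \emph{end edges} running around the cut. Choose a disc $\Delta$ which contains all of the band except for the part of this edge carrying the two kinks and the cut.

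Call an edge of our curve \emph{free} if it separates index 0 from index 1, and is not the $Y_1$ side of an outer segment. Every face of index 0 has a free edge on its boundary.

\medskip
\emph{Step 3: the angles.} At each overlap we prescribe lifts of the tangent direction, denoted $\theta$ on $Y_1$ and $\theta'$ on $Y_2$. Let $p,q$ be the two strands of the diagram there, and $p_i,q_i$ their copies in $Y_i$. Write $\alpha=\theta(q_1)-\theta(p_1)$. At an ordinary crossing let $q$ be the upper strand, and take $\alpha\in(\pi,3\pi)$. At a flat crossing, name the strands so that we may take $\alpha\in(0,\pi)$. In both cases take
$$\theta'(p_2)=\theta(p_1)+3\pi,\qquad \theta'(q_2)-\theta(p_1)\in(\pi,3\pi).$$
We may still add a common multiple of $2\pi$ at each overlap. Each kink adjoins exactly one outer segment. So we can arrange that the prescribed values of $\theta$ agree along the $Y_1$ side of every outer segment.

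Let $T$ be a large integer. In each free edge insert at least one $G_+$ and at least one $G_-$. Choose their numbers so that the resulting curve $Y$ has a global angle function $\theta$, with the prescribed values on $Y_1$ and with $\theta=\theta'+2\pi T$ on $Y_2$. Only the insertions in the end edges depend on $T$.

Then $\omega(Y)=0$, and $Y$ is rigid. Indeed, the overlaps have four corners, each old face of index 0 has at least five, each segment has at least four, and the other faces were checked in Step 1. If labels are computed from $\theta$ on $Y_1$ and from $\theta'=\theta-2\pi T$ on $Y_2$, then:
\begin{itemize}
\item[(L1)] self-crossings of $Y_1$, and of $Y_2$, have labels in $\{-1,0,1\}$;
\item[(L2)] crossings of $y_1\subset Y_1$ with $y_2\subset Y_2$ have $k(y_1,y_2)\in\{0,1\}$;
\item[(L3)] at a crossing of $C$, we have $k(p_1,q_1)=0$ if it is flat, and $k(p_1,q_1)=1$ if it is ordinary with $q$ over $p$.
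\end{itemize}

\medskip
\emph{Step 4: the colors.} Fix $T$ so large that, with respect to $\theta$, we have $k(y_1,y_2)>0$ at all crossings and contacts between $Y_1$ and $Y_2$. In particular $Y_2$ passes over $Y_1$ in $K$.

Color $Y_2$ and the end edges, with their beads, by $g$. For an edge $e$ of $Y_1$, let $\mu(e)\in\Gamma(C)$ be the generator of the corresponding edge of $C$. (On a side of an overlap, $\mu$ changes at the crossing with $Y_1$.) Let $i(e)$ be the winding number around $e$ of $Y_2$, closed up across the cut. Color $e$ by
$$g^{-i(e)}\mu(e)\,g^{i(e)}.$$
Our convention is that passing under an edge from its right to its left reads its color. The Wirtinger relations then hold where $Y_1$ passes under $Y_2$. They hold at self-crossings of $Y_1$ by (L3), since $i$ is constant near such a crossing. All other crossings involve a single color. This defines $\rho$.

A contact of label 0 does not join $Y_1$ to $Y_2$. Outside $\Delta$, and along $Y_2$, all colors equal $g$. So we need only consider contacts of $Y_1$ with itself. In an inner segment, or in a face within a bead, all $Y_1$ sides have the same color. In an outer segment, the only $Y_1$ side bordering index 0 carries no beads, and it shares a corner with each of the two sides bordering the overlaps. So a contact of $Y_1$ with itself cuts off a corner, and has the label of that crossing. If this label is 0, the crossing is flat and the colors commute. Thus Lemma \ref{obs} applies to $Y$ and $\rho$.

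\section{Proof of main result}\label{prf}

We use the following theorem, which is proved in Section \ref{alg}.

\begin{thm}\label{group}
There is a marked diagram $C$ such that $\Gamma(C)$ has unsolvable word problem.
\end{thm}

\begin{proof}[Proof of Theorem \ref{main}]
Let $Y$ be constructed from this $C$. Given a word $w$ in the generators of $\Gamma(C)$, draw in $\Delta$ the diagram of a loop which represents $w$ by passing over and under the edges of $C$. Let it cross the band only in outer segments, away from the beads. Add kinks to make its Whitney number 1.

We make it into a formal curve $x$ with $\omega=0$. Throughout this proof, labels on $Y_2$ are computed from $\theta'$. We prescribe:
\begin{itemize}
\item label 0 at every self-crossing of $x$;
\item $k(y_1,x)=0$ where the loop passes over $Y_1$, and $k(y_1,x)=-1$ where it passes under;
\item $k(y_2,x)=-1$ at every crossing with $Y_2$.
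\end{itemize}
Let $x_w$ be a realization. It has $b$ inserted curls $\ell_+$ and $b+1$ inserted curls $\ell_-$, for some $b$. Both $x_w$ and $b$ are computable from $w$. Let $z$ be a small figure eight curve in the unbounded face of $Y$. Since $[0]=0$ when $\omega=0$, we have
\begin{equation}\label{eq}
\Lambda(x_w)=(2b+1)(t^{-1}-t)=\Lambda(zW^b).
\end{equation}
The theorem follows once we show that these three statements are equivalent:
\begin{itemize}
\item[(a)] $w=1$ in $\Gamma(C)$;
\item[(b)] $Y\cup x_wW^N\sim Y\cup zW^{b+N}$;
\item[(c)] $Y\cup x_wW^N$ is splittable.
\end{itemize}
Clearly (b) implies (c).

\emph{(c) implies (a).} The curve $x_wW^N$ has a lift with the prescribed labels. It passes under $Y_2$ always, and under $Y_1$ exactly where the original loop passes under $C$. Passing under $Y_2$, from winding number $i$ to winding number $i'$, reads $g^{-i}g^{i'}$. Passing under $Y_1$ reads $g^{-i}\mu^{\pm1}g^{i}$. The product telescopes to a conjugate of $w$, and it is trivial by Lemma \ref{obs}.

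\emph{(a) implies (b).} By (L1) we may regard $Y_1\cap\Delta$ as a marked diagram of a long knot. Label 0 means flat, and $k(y,y')=1$ means that $y'$ is over $y$. By (L3), it is $C$ cut open, with some one-strand tangles inserted in its edges. The two ends of such a tangle have the same Wirtinger generator. So the relations of $\Gamma(C)$ hold in the group of this diagram, and our loop is trivial in that group.

Thus, in the complement of the long knot, the loop is a product of conjugates of commutators at flat crossings. Such a commutator is represented by a small circle around the crossing, passing over the upper strand and under the lower one. This circle can be contracted if we temporarily switch the crossing.

Hence, keeping the plane curve $Y$ fixed, we can deform the loop within $\Delta$ to a small counterclockwise circle in the unbounded face. We use Reidemeister moves with respect to $Y_1$, allowing the loop to pass through itself, and allowing it to pass a flat crossing with any over and under pattern. Make the deformation generic with respect to $Y_2$ as well, and at each stage assign labels by the three rules above.

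We check that every step is a formal move. This is clear for kinks and bigons. At a triple point with at least two strands of $x$, the defect is zero or the difference of two numbers in $\{-1,0\}$. At a triple point of $x$ with strands $y,y'$ of $Y$, the defect is
$$k(y,y')+k(y',x)-k(y,x).$$
There are three cases.
\begin{itemize}
\item If $y,y'\subset Y_2$, it equals $k(y,y')$, and (L1) applies.
\item If $y\subset Y_1$ and $y'\subset Y_2$, it lies in $\{0,1\}-1+\{0,1\}$, by (L2).
\item If $y,y'\subset Y_1$, we may assume $k(y,y')\in\{0,1\}$. The defect leaves $\{-1,0,1\}$ only if $y'$ is over $y$ at an ordinary crossing, while $x$ is over $y'$ and under $y$. This does not occur in a Reidemeister move.
\end{itemize}

The final formal circle has true Whitney number 1 and $\omega=0$, so it is realized by $z$. By Proposition \ref{transfer}, $Y\cup x_w\approx Y\cup z\approx Y\cup zW^b$. Now \eqref{eq} and Proposition \ref{uniform} give (b).
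\end{proof}

\section{The word problem}\label{alg}

It remains to prove Theorem \ref{group}. By a \emph{meridian} of a knot group, or of a quotient of it, we mean a conjugate of a Wirtinger generator. A pair of meridians determines an arc joining the knot to itself. Push a finger of the knot along this arc and over the strand at its other end. This produces a crossing whose generators are simultaneously conjugate to the given pair. Declaring the crossing flat makes the pair commute. So it suffices to find a knot group whose quotient by finitely many commutators of meridians has unsolvable word problem.

We use three known results.
\begin{enumerate}
\item (Novikov, Boone; see \cite{mi}.) There is a finitely presented group $P$ with unsolvable word problem.
\item (The Adian--Rabin construction, in the form of \cite[\S3]{mi}.) If $Q$ is finitely presented and $1\neq p\in Q$, then $Q$ embeds in a finitely presented group which is the normal closure of $p$.
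\item (\cite{ga},\cite{j}.) If a finitely generated group is the normal closure of one element, then some knot group maps onto it, taking a meridian to that element.
\end{enumerate}

Apply (2) to $Q=P*\langle s\rangle*A_7$, with $s$ of infinite order and $p\in A_7$ of order 6. Call the resulting group $L$. Since $A_7$ is simple, $L$ is perfect, and it is the normal closure of $p^2$ and also of $p^3$. The element $(p,1)$ normally generates $L\times\Z$. By (3) there are a knot group $\Pi$ and a surjection $f:\Pi\to L\times\Z$ taking a meridian to $(p,1)$.

Letting $u,v$ run over all pairs of meridians with $f(u)=f(v)$, define
$$B=\Pi/\langle\!\langle\, [u,v]\,\rangle\!\rangle,\qquad A=\Pi/\langle\!\langle\, uv^{-1}\rangle\!\rangle .$$
We have surjections $B\to A\to L\times\Z$. Let $H$ be the kernel of $B\to A$.

\begin{lemma}\label{central}
An element of $A$ whose image in $L\times\Z$ is central, is itself central. The group $A$ is finitely presented.
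\end{lemma}

\begin{proof}
Such an element conjugates each meridian to a meridian with the same image, and hence to itself. So the kernel of $A\to L\times\Z$ is central. It is finitely generated as a normal subgroup, because $A$ is finitely generated and $L\times\Z$ is finitely presented. Therefore it is a finitely generated abelian group, and $A$ is finitely presented.
\end{proof}

\begin{prop}\label{nil}
$H$ is nilpotent and finitely generated.
\end{prop}

\begin{proof}
By Lemma \ref{central}, $H$ is the normal closure of finitely many elements $u_jv_j^{-1}$ with $f(u_j)=f(v_j)$. For a meridian $u$ of $B$, let $M_u$ be the subgroup generated by all meridians with the same image as $u$. It is abelian and is normalized by $H$. So $H_u=M_u\cap H$ is an abelian normal subgroup of $H$. It contains the commutators of $u^{\pm1}$ with all elements of $H$.

Let $u$ run over a finite set of meridians which generates $B$ and includes the $u_j$. The product of these $H_u$ is normalized by each such $u$, and it contains every $u_jv_j^{-1}$. So it equals $H$. By Fitting's theorem, a product of finitely many abelian normal subgroups is nilpotent.

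Now $V=H/[H,H]$ is a finitely generated $\Z[A]$-module. Each meridian $u$ centralizes $H_u$, so $(u-1)^2=0$ on $V$, and therefore
$$u^k=1+k(u-1)\quad\text{on }V.$$
By Lemma \ref{central}, $u^6$ is central in $A$. So $u^6=v^6$ for any two meridians of $A$, and $6(u-v)=0$ on $V$. Hence $u^2v^{-2}$ acts trivially on $3V$, and $u^3v^{-3}$ acts trivially on $2V$.

For $k=2,3$, let $S_k$ be the normal subgroup of $A$ generated by all $u^kv^{-k}$. Its image in $L\times\Z$ is a normal subgroup of $L$ modulo which $p^k$ is central. Since $L$ is perfect and is the normal closure of $p^k$, this image is all of $L$. Thus $A/S_k$ is a central extension of $\Z$, and so is abelian.

It follows that $[A,A]$ acts trivially on $2V+3V=V$. Then $V$ is a finitely generated module over $\Z[u,u^{-1}]/(u-1)^2$, and hence a finitely generated abelian group. A nilpotent group with finitely generated abelianization is finitely generated.
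\end{proof}

\begin{proof}[Proof of Theorem \ref{group}]
Both $H$ and $A$ are finitely presented, so $B$ is too. Hence finitely many of the commutators $[u,v]$ suffice to define $B$ as a quotient of $\Pi$. Thus $B=\Gamma(C)$ for some marked diagram $C$.

Choose lifts to $B$ of $s$ and of the generators of $P$. For a word $w$ in the generators of $P$, put $a=[w,s]$ and $b=[w,s^2]$. Let
$$w^*=[\,\cdots[[a,b],b],\dots,b\,],$$
where the number of entries $b$ is a fixed positive integer, at least the nilpotency class of $H$.

If $w=1$ in $P$, then $w$ is central in $A$ by Lemma \ref{central}. So $a,b\in H$, and $w^*=1$ in $B$. If $w\neq1$ in $P$, then the images of $a,b$ in $L$ are distinct members of the standard free basis of the kernel of $P*\langle s\rangle\to P\times\langle s\rangle$. So $w^*\neq1$. A solution of the word problem for $B$ would therefore solve it for $P$.
\end{proof}

\end{document}
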